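\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newenvironment{Proof}{\noindent{\bf Proof.}\ }{\hfill$\square$\par\medskip}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\P{\mathbb P}\def\T{\mathbb T}\def\Fq{{\mathbb F_q}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cW{\mathcal W}
\def\bH{\mathbf H}\def\bR{\mathbf R}\def\bW{\mathbf W}
\def\fa{\mathfrak a}\def\fd{\mathfrak d}\def\fn{\mathfrak n}\def\fS{\mathfrak S}
\def\Coh{\mathrm{Coh}}\def\CH{\mathrm{CH}}\def\DM{\mathrm{DM}}\def\GL{\mathrm{GL}}
\def\Fr{\mathrm{Fr}}\def\Fix{\mathrm{Fix}}\def\id{\mathrm{id}}\def\pr{\mathrm{pr}}
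\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Pic}{Pic}
\let\phi\varphi \let\le\leqslant \let\ge\geqslant

\begin{document}
\title{Drinfeld modular varieties of arbitrary rank:\\
Hecke correspondences and Parshin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare Hecke correspondences modulo rational equivalence with Hecke operators on automorphic forms. On a Drinfeld modular variety of any rank and fine level, the unramified Hecke correspondences span a finite dimensional semisimple algebra in the Chow group, and every character of this algebra comes from a cusp form. The same holds, up to a Tate summand, for the projective modular varieties of Laumon, Rapoport and Stuhler. From this we deduce the conjectures of Parshin, Beilinson and Tate for the good reductions of the latter varieties in every even rank.
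\end{abstract}

\tableofcontents

\section*{Introduction}

Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $\Fq$, and let $A$ be the ring of functions regular outside a place $\infty$. For $r\ge2$ and a fine level $K$, the Drinfeld modular variety $M=M^r_{A,K}$ is smooth of dimension $r-1$ over $F$. Basson, Breuer and Pink \cite{BBP} compare analytic and algebraic modular forms on $M$, deduce finite dimensionality, and determine the action of the Hecke correspondences. In this article we prove a comparison and a finiteness theorem for the correspondences themselves, viewed as algebraic cycles.

An unramified Hecke operator $T$ defines a class $[T]\in\CH^{r-1}(M\times M)\otimes\C$. In $\ell$-adic cohomology the relations between such classes are governed by complex valued automorphic forms on $\GL_r$. The conjectures of Bloch and Beilinson suggest that automorphic forms also govern the relations modulo rational equivalence; compare \cite{Qiu} for Shimura varieties. For $r=2$ this follows from the theory of the Jacobian. For larger $r$ it is not even clear that the classes $[T]$ span a space of finite dimension.

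Our first main result, Theorem \ref{Main}, states that they span a finite dimensional semisimple algebra whose characters are systems of Hecke eigenvalues of cusp forms. Thus \emph{a Hecke operator that annihilates the cusp forms of a suitable level is rationally equivalent to zero.} There is no restriction on $r$, on $A$, or on the characteristic. The theorem also covers the projective varieties that Laumon, Rapoport and Stuhler \cite{LRS} attach to a division algebra of dimension $r^2$ over $F$. There the algebra has a further factor, which cuts out a sum of Tate motives over $\bar F$.

Our second main result concerns a smooth projective variety $V$ over a finite field. Parshin's conjecture says that $K_i(V)\otimes\Q=0$ for $i>0$, and Beilinson's conjecture says that rational and numerical equivalence agree on $V$ with rational coefficients. The first holds for curves by Harder \cite{Harder}. By work of Soul\'e, Geisser and Kahn \cite{Soule,Geisser,Kahn}, both hold when $V$ satisfies the Tate conjecture and its motive is of abelian type. In Theorem \ref{Parshin} we prove that \emph{the conjectures of Parshin, Beilinson and Tate hold for the good reductions of the projective modular varieties of every even rank and every level.} We do not use that their motives are finite dimensional in the sense of Kimura. For odd $r$ we prove the three conjectures in every weight except $(r-1)/2$. We do not settle that weight, and we do not show that each cusp form occurring in Theorem \ref{Main} also occurs in cohomology.

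The method is to lift relations between Hecke operators from functions to motivic sheaves. We construct enough motivic Hecke kernels that vanish identically on the moduli stack of vector bundles. A twisted trace of Frobenius turns each of them into a rational equivalence. Vanishing statements of this kind are known in the geometric Langlands program \cite{FGV,Gaitsgory}, where they are proved with perverse sheaves. Since $\ell$-adic realisation is not known to be conservative, they cannot be imported, and we need a proof by geometry alone.

Several ideas are borrowed. The tower of Fourier transforms and the Springer sheaves on torsion sheaves are due to Drinfeld and Laumon \cite{Laumon}. Our level structure is the compact approximation to the Whittaker model of Howe and Rodier \cite{Rodier}, whose categorical form is due to Raskin \cite{Raskin}. Proposition \ref{Fock} is a version with moving points of the geometric Casselman--Shalika formula \cite{FGVW}; a motivic version at a single point is in \cite{CHS}. The passage from sheaves to cycles follows Feng, Yun and Zhang \cite{FYZ} and Feng and Khan \cite{FK}, and rests on work of Varshavsky \cite{Var} and Jin \cite{Jin}. The final argument with eigenvalues of Frobenius is Soul\'e's.

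\subsubsection*{Outline of this paper}

In Section \ref{S1} we attach motivic Hecke operators to equivariant motives on powers of the curve. In Section \ref{S2} we show that every Whittaker motive arises from a single basic one by such an operator. In Section \ref{S3} we deduce two vanishing statements for kernels, and in Section \ref{S4} we convert them into relations in the Chow group.

In Section \ref{S5} the first family of relations shows that the eigenvalues on cycles are automorphic, and the second that they belong to the discrete spectrum. In Section \ref{S6} a Chern class computation disposes of the residual spectrum and yields Theorem \ref{Main}. The final Section \ref{S7} combines this with the congruence relation.

\section{Motives and Hecke operators}\label{S1}

Fix a non-empty finite set $\Sigma$ of closed points of $X$, and put $Y:=X\smallsetminus\Sigma$. In Sections \ref{S1}--\ref{S3} we work over a perfect field $k\supset\Fq$, which we omit from the notation.

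A \emph{motive} on an algebraic stack $Z$ is an object of the category $\DM(Z)$ of Beilinson motives with complex coefficients, with its six operations \cite{CD}, \cite[App.\,A]{Khan}. Chow groups have complex coefficients until Section \ref{S7}. We put $\Phi\langle n\rangle:=\Phi(n)[2n]$ and write $\sim$ for isomorphism up to such a twist. We write $\Phi(z)$ for a stalk and $\int$ for direct image with compact supports, displaying the variables as one does for functions. We use the following standard facts.
\begin{itemize}
\item[(M1)] A motive whose geometric stalks vanish is zero. Hence, if an integral is non-zero, so is the integral over some stratum of any finite stratification, and over some geometric fibre of any morphism. In applying this we enlarge $k$ without comment.
\item[(M2)] If $f$ is a torsor under a vector bundle or a vector bundle stack, then $f^*$ is fully faithful and $f_!f^*\sim\id$.
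\item[(M3)] Fix a non-trivial character $\psi$ of $\Fq$, and let $\cA(g)$ be the Artin--Schreier motive of a function $g$. Its integral over an affine space vanishes if $g$ is affine and non-constant. Hence the Fourier transform on a vector bundle is an equivalence.
\item[(M4)] Let $p:P\to Z$ and $p':P'\to Z$ be representable and proper, with $P,P'$ smooth quotient stacks of dimension $e$. Then $\Hom(p_*\C,p'_*\C[i])$ is $\CH_e(P\times_ZP')$ for $i=0$, and zero for $i>0$.
\item[(M5)] Through $\ell$-adic realisation and an isomorphism $\bar\Q_\ell\cong\C$, a constructible motive over $\Fq$ has a trace function, compatibly with pullbacks, tensor products and representable integrals.
\end{itemize}

Let $\Coh^d$ be the stack of torsion sheaves of length $d$ on $Y$. The stack of such sheaves with a complete flag is smooth of dimension $0$. It maps properly to $\Coh^d\times Y^d$ by recording the supports of the graded pieces. Let $\cS_d$ be the direct image of the constant motive. For $d=d_1+d_2$ we have convolution and restriction,
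$$(\cL_1*\cL_2)(Q):=\int_{Q_1\subset Q}\cL_1(Q_1)\otimes\cL_2(Q/Q_1),\qquad
\Res\cL(Q_1,Q_2):=\int_{Q}\cL(Q),$$
where the second integral is over the stack of extensions $0\to Q_1\to Q\to Q_2\to0$.

\begin{Lem}\label{Springer}
The motive $\cS_d$ is naturally equivariant under the symmetric group $\fS_d$. The isomorphism $\cS_{d_1}*\cS_{d_2}\cong\cS_d$ is $\fS_{d_1}\times\fS_{d_2}$-equivariant, and $\Res\cS_d$ is induced from the $\fS_{d_1}\times\fS_{d_2}$-equivariant motive $\cS_{d_1}\boxtimes\cS_{d_2}$.
\end{Lem}

\begin{Proof}
Everything is evident where the $d$ points are distinct. The stack of torsion sheaves with two complete flags has dimension $0$, and the locus where two points coincide has smaller dimension \cite{Laumon}. By (M4), homomorphisms between the motives $w^*\cS_d$ for $w\in\fS_d$ therefore extend uniquely from the open locus. This proves the first two assertions. The same holds for the motives $w^*(\cS_{d_1}\boxtimes\cS_{d_2})$, and these admit no extensions among each other.

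A flag of $Q$ determines flags of $Q_1$ and $Q_2$ and a shuffle $w$. For fixed $w$ these data form an iterated vector bundle stack of rank $0$ over the stack of pairs of flagged sheaves. Thus $\Res\cS_d$ is a successive extension, and hence the direct sum, of the $w^*(\cS_{d_1}\boxtimes\cS_{d_2})$. So the equivariant isomorphism on the open locus extends.
\end{Proof}

To an $\fS_d$-equivariant motive $\cF$ on $Y^d$ we associate the motive
$$\cL_\cF:=\Bigl(\int_{Y^d}\cS_d\otimes\cF\Bigr)^{\fS_d}$$
on $\Coh^d$. By the lemma $\cL_\cF*\cL_{\cF'}$ is associated to the motive induced from $\cF\boxtimes\cF'$, and we obtain
\begin{equation}\label{Comm}
\cL_\cF*\cL_{\cF'}\cong\cL_{\cF'}*\cL_\cF,\qquad
\Res\cL_\cF\cong\Bigl(\int_{Y^d}(\cS_{d_1}\boxtimes\cS_{d_2})\otimes\cF\Bigr)^{\fS_{d_1}\times\fS_{d_2}}.
\end{equation}

The functions on all $\Coh^d(\Fq)$ form the Hall algebra $\bH$. It is the tensor product over the closed points $x\in Y$ of rings of symmetric functions \cite[Ch.\,III,\,V]{Mac}. The elementary function $e_{x,i}$ is $q_x^{i(i-1)/2}$ times the characteristic function of $k(x)^i$, where $q_x:=|k(x)|$. The characteristic function $h_\fa$ of the sheaves with divisor $\fa$ is a product of complete symmetric functions. Let $s_\mu$ be the product of Schur functions attached to a collection of partitions $\mu=(\mu_x)$, and let $\bH_n$ be the quotient of $\bH$ by all $e_{x,i}$ with $i>n$. The unramified Hecke algebra of $\GL_r$ is
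$$\T:=\bH_r[\,e_{x,r}^{-1}\mid x\in Y\,].$$

A character $\lambda$ of $\T$ is a \emph{system of rank $r$}, that is, a multiset $\lambda_x$ of $r$ non-zero numbers for each $x$. Systems can be added, dualised, and twisted by $z^{\deg x}$. We call $\lambda$ \emph{cuspidal} if it is the system of eigenvalues of a cusp form unramified on $Y$. By Lafforgue \cite{Laf} it then consists of the Frobenius eigenvalues of an irreducible lisse sheaf on $Y$, and it has a real \emph{weight} $\omega$: all entries of $\lambda_x$ have absolute value $q_x^{\omega/2}$.

\section{Whittaker motives}\label{S2}

Fix an effective divisor $N$ over $\Fq$ with support $\Sigma$. Put $\Theta:=\Omega_X(2N)$ and choose a generator $\nu$ of $\Theta$ near $\Sigma$. Let $\cC_n$ be the stack of coherent sheaves $E$ on $X$ of generic rank $n$ that are locally free near $\Sigma$ and trivialised along $2N$. Let $\cC'_n$ classify in addition a homomorphism $s:\Theta^{n-1}\to E$ that equals the first basis vector along $N$. Let $\cB_n$ and $\cB'_n$ be the open substacks where $E$ is locally free. The non-empty fibres of the projection $\pi:\cB'_n\to\cB_n$ are affine spaces. A superscript $d$ indicates the locus where $\deg E=\binom n2\deg\Theta+d$.

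The vector group $H_n:=\ker(\GL_n(\cO_{2N})\to\GL_n(\cO_N))$ acts on these stacks. It carries the linear form
$$\chi(h):=\res_\Sigma\Bigl(\nu\sum_{i=1}^{n-1}h_{i,i+1}\Bigr).$$
We call a motive $\Phi$ \emph{$\chi$-equivariant} if its pullback under the action is isomorphic to $\cA(\chi)\boxtimes\Phi$. For a scheme $S$ of finite type, let $\cW^d_n(S)$ be the full subcategory of $\chi$-equivariant motives on $\cB_n^{\prime d}\times S$. We omit $S$ when it is a point. A motive $\cL$ on $\Coh^e\times S$ defines a functor $\cW^d_n(S)\to\cW^{d+e}_n(S)$ by
$$(K_\cL\Phi)(E',s):=\int_{E\subset E'}\Phi(E,s)\otimes\cL(E'/E),$$
where $E$ must contain the image of $s$. The same formula applies on $\cC'_n$ and, without $s$, on $\cB_n$. These functors commute with $\pi_!$, and their composition corresponds to convolution.

\begin{Lem}\label{Fourier}
There is a functor $I:\cW^d_n(S)\to\cW^d_{n+1}(S)$ that is an equivalence onto the objects supported where $s$ vanishes nowhere. Its right adjoint $J$ satisfies $JI\cong\id$ and $JK_\cL\cong K_\cL J$. Both commute with base change in $S$.
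\end{Lem}

\begin{Proof}
Over a point $E$ of $\cC_n$, let $\mathbf V$ be the space $\Hom(\Theta^{n-1},E)$, and let $\mathbf E$ be the stack of extensions of $E$ by $\Theta^n(-2N)=\Theta^{n-1}\otimes\Omega_X$. By Serre duality we have locally $\mathbf V=\ker(V_0\to V_1)$ and $\mathbf E=[V_0^\vee/V_1^\vee]$ for a map of vector bundles. So by (M2) and (M3) the Fourier transform is an equivalence $\DM(\mathbf V)\to\DM(\mathbf E)$.

We view $\mathbf E$ as the stack of extensions of $E$ by $\Theta^n$ with a splitting along $2N$. This is the locus in $\cC'_{n+1}$ where $s$ equals the first basis vector along $2N$. Now $H_{n+1}$ is the product of its first column, the rest of its first row, and $H_n$. The form $\chi$ vanishes on the first column, and $\cC'_{n+1}$ is the product of that group with $\mathbf E$. The row acts on $\mathbf E$ by translations. With the appropriate sign in the Serre pairing, $\chi$-equivariance under the row corresponds to having support in $\cC'_n\subset\mathbf V$. We thus obtain an equivalence $\tilde I$ between the $\chi$-equivariant motives on $\cC'_n\times S$ and those on $\cC'_{n+1}\times S$.

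The subsheaves of an extension that contain $\Theta^n$ correspond to the subsheaves of $E$, compatibly with the Serre pairing. Hence $\tilde I$ commutes with $K_\cL$. Finally, the preimage of $\cB_n$ in $\cC'_{n+1}$ is the open locus in $\cB'_{n+1}$ where $s$ vanishes nowhere. Let $I$ be $\tilde I$ followed by extension by zero from this locus, and let $J$ be restriction followed by $\tilde I^{-1}$. Restriction commutes with $K_\cL$, because the open conditions pass to subsheaves.
\end{Proof}

The stack $\cC_1^{\prime0}=\cB_1^{\prime0}$ is isomorphic to $H_1$. Let $W_1$ be the constant motive on it, and put $W_n:=I^{n-1}W_1$. For an equivariant motive $\cF$ on $Y^d$ we set
$$\Xi_n\cF:=K_{\cL_\cF}W_n\in\cW^d_n,\qquad\text{so that}\quad J\,\Xi_{n+1}\cF\cong\Xi_n\cF.$$
Our aim is to show that all objects have this form.

For $y\in Y^d(S)$ put $R_y:=K_{\cS_d(\,\cdot\,,y)}$, so that $R_y=R_{y_d}\cdots R_{y_1}$. For $d=1$ this is pullback along a $\P^{n-1}$-bundle followed by a proper direct image. It therefore has the left adjoint
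$$(L_y\Phi)(E,s):=\int_{E\subset E^+}\Phi(E^+,s)\langle n-1\rangle,$$
where $E^+/E$ has length one and support $y$. For general $d$ the left adjoint is $L_y:=L_{y_1}\cdots L_{y_d}$. The isomorphisms $R_y\cong R_{wy}$ from Lemma \ref{Springer} induce isomorphisms $L_y\cong L_{wy}$. All this is compatible with base change and with tensor products by motives on $S$. By adjunction we also have $L_yI\cong IL_y$.

\begin{Lem}\label{Basic}
\begin{itemize}
\item[(a)] $\cW^d_n(S)=0$ for $d<0$. For $d<n$ every object is supported where $s$ vanishes nowhere.
\item[(b)] The functor $\cF\mapsto W_n\boxtimes\cF$ is an equivalence $\DM(S)\to\cW^0_n(S)$.
\item[(c)] Let $y$ be the universal point of $Y^d$, and $\pr:\cB'_n\times Y^d\to\cB'_n$ the projection. For every motive $\cF$ on $Y^d$ the map $\pr_!R_y(W_n\boxtimes\cF)\to\pr_*R_y(W_n\boxtimes\cF)$ is an isomorphism.
\end{itemize}
\end{Lem}

\begin{Proof}
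Both (a) and (b) are clear for $n=1$. Twisting by $-\Delta$ identifies the locus where $s$ has zero divisor $\Delta$ with the locus in degree $d-n\deg\Delta$ where $s$ vanishes nowhere. So (a) and (b) follow by induction from Lemma \ref{Fourier}.

For (c) it suffices to show that $j_!=j_*$ on the motive in question, where $j$ is induced by $Y^d\subset X^d$. This motive is the restriction of $\tilde I^{n-1}R_y(W_1\boxtimes\cF)$, with $R_y$ formed on $\cC'_1$. The equivalences $\tilde I$ commute with $j^*$, and hence with both its adjoints. So we may assume that $n=1$. Then the support lies in the locus where $\sum y_i$ is the divisor of $\coker s$, and this locus is closed in $\cC'_1\times X^d$.
\end{Proof}

\begin{Lem}\label{Heis}
Let $n\ge2$ and $d<n$. For $y,y'\in Y(S)$ and $\Phi\in\cW^d_n(S)$ we have
$$L_{y'}R_y\Phi\ \cong\ R_yL_{y'}\Phi\ \oplus\ (\Phi\otimes\C_{\{y=y'\}}).$$
\end{Lem}

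\begin{Proof}
By Lemma \ref{Basic} (a) we may work at points $(E,s)$ where $s$ vanishes nowhere. Let $Z$ classify in addition the bundles $E'$ of the same degree that contain the image of $s$ and satisfy $E(-y)\subset E'\subset E(y')$. Up to the twist $\langle n-1\rangle$, the two composites have the kernels $p^\pm_*\C$ for proper maps $p^\pm:P^\pm\to Z$. Here $P^+$ classifies the intermediate bundles $E^+\supset E,E'$, and $P^-$ classifies the intermediate bundles $E^-\subset E,E'$ containing the image of $s$.

On the $\P^{n-1}$-bundle over $P^-$ of all upper modifications $E^+$ of $E$ at $y'$, the condition $E'\subset E^+$ is the vanishing of a section of the bundle $\Hom(E'/E^-,E(y')/E^+)$ of rank $n-1$. The zero locus maps to $P^+$. Pullback, followed by integration against the localised Euler class, gives a map $p^+_*\C\to p^-_*\C$. Over the closed locus $Z_0$ where $y=y'$ and $E=E'$, the map $p^+$ is a $\P^{n-1}$-bundle, and integration gives a map $p^+_*\C\to\C_{Z_0}\langle1-n\rangle$. We check on stalks that the sum of the two maps is an isomorphism.

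If $E\ne E'$, either both fibres are empty, or they are the points $E+E'$ and $E\cap E'$ and the section has a single simple zero. If $E=E'$ and $y\ne y'$, both are empty. Over $Z_0$ they are $\P^{n-1}$ and $\P^{n-2}$, with hyperplane classes $\zeta$ and $\zeta'$, and the Euler class is $\sum_i\zeta^{n-1-i}(-\zeta')^i$. So the first map sends $\zeta^i$ to $(-\zeta')^i$, and the second detects $\zeta^{n-1}$.
\end{Proof}

\begin{Lem}\label{Cons}
If $d>0$ and $0\ne\Phi\in\cW^d_n$, then $L_x\Phi\ne0$ for some geometric point $x$ of $Y$.
\end{Lem}

\begin{Proof}
Suppose that $\Phi(E,s)\ne0$ for a pair with $s(x)=0$. Consider the smooth projective variety of chains of $n$ upper modifications of $E(-x)$ at $x$. The chains ending in $E$ form the flag variety of $\GL_n$, and its normal bundle is its cotangent bundle, as in the Springer resolution. Its self-intersection number is thus $\pm n!$. Its Gysin and restriction maps therefore exhibit a twist of $\Phi(E,s)$ as a direct summand of $(L_x^n\Phi)(E(-x),s)$.

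If there is no such pair, then $n>1$ and $\Phi\cong I\Phi'$. As $L_xI\cong IL_x$, we conclude by induction on $n$.
\end{Proof}

For $\Phi\in\cW^d_n$ and the universal point $y$ of $Y^d$, Lemma \ref{Basic} (b) lets us write $L_y\Phi=W_n\boxtimes\Lambda\Phi$. The motive $\Lambda\Phi$ on $Y^d$ is equivariant, and it is constructible if $\Phi$ is.

\begin{Prop}\label{Fock}
For $n>d$ and $\Phi\in\cW^d_n$ we have $\Phi\cong\Xi_n\Lambda\Phi$. Consequently, for arbitrary $m$ and $\Phi\in\cW^d_m$, and any $n_0>\max(d,m)$, the motive $\cF:=\Lambda I^{n_0-m}\Phi$ satisfies
$$\Xi_n\cF\cong I^{n-m}\Phi\qquad\text{for all }m\le n\le n_0.$$
\end{Prop}

\begin{Proof}
The second assertion follows from the first by applying $J$. For the first, put $\tilde\Xi\cF:=\pr_!R_y(W_n\boxtimes\cF)$ for any motive $\cF$ on $Y^d$. If $\cF$ is equivariant, then $\Xi_n\cF$ is the invariant part of $\tilde\Xi\cF$. By Lemma \ref{Basic} (b) and (c) the functor $\Lambda$ is left adjoint to $\tilde\Xi$.

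The composite $\Lambda\tilde\Xi$ has the kernel $\cK$ on $Y^d\times Y^d$ defined by $L_{y'}R_yW_n=W_n\boxtimes\cK$. Since lowering kills $W_n$, repeated use of Lemma \ref{Heis} gives $\cK\cong\bigoplus_w\C_{\Gamma_w}$, where $\Gamma_w$ is the graph of $w\in\fS_d$. The counit $\Lambda\tilde\Xi\to\id$ comes from a map $\cK\to\C_{\Gamma_1}$, namely restriction to the diagonal followed by the counit of $L_y$ and $R_y$. This map is non-zero, because $R_yW_n\ne0$. Its translates under $\fS_d$ are non-zero maps $\cK\to\C_{\Gamma_w}$. But $\Hom(\C_{\Gamma_w},\C_{\Gamma_{w'}})$ is $\C$ for $w=w'$ and zero otherwise. Hence the translates of the counit give an isomorphism $\Lambda\tilde\Xi\cF\to\bigoplus_ww^*\cF$. For equivariant $\cF$ it follows that the counit restricts to an isomorphism $\Lambda\Xi_n\cF\to\cF$.

By the definition of the equivariant structure on $\Lambda\Phi$, the unit $\Phi\to\tilde\Xi\Lambda\Phi$ factors through $\Xi_n\Lambda\Phi$. The composite $\Lambda\Phi\to\Lambda\Xi_n\Lambda\Phi\to\Lambda\Phi$ is the identity, so $\Lambda$ kills the cone of $\Phi\to\Xi_n\Lambda\Phi$. By Lemma \ref{Cons} and induction on $d$, this cone is zero.
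\end{Proof}

We also need the classical counterpart. Let $\bW^d_n$ be the space of $\psi\circ\chi$-equivariant functions on $\cB_n^{\prime d}(\Fq)$, with the inner product for the groupoid measure. We use the same symbols for motives and functors as for their traces, and we write $f\Phi$ for $K_f\Phi$.

\begin{Lem}\label{Shin}
The functions $s_\mu W_n$, for all $\mu$ of degree $d$ with at most $n$ parts at each point, form an orthogonal basis of $\bW^d_n$ and have equal norms. Moreover $I(s_\mu W_n)=s_\mu W_{n+1}$.
\end{Lem}

\begin{Proof}
Separating the zero divisors of $s$ and applying $J$ repeatedly is the usual Fourier expansion on the mirabolic subgroup. It identifies $\bW^d_n$, isometrically up to a constant and compatibly with Hecke operators, with the unramified Whittaker functions away from $\Sigma$ that are supported on the coweights $\mu$ in question. The function $W_n$ is supported at $\mu=0$. By Shintani's formula \cite{Shintani}, in the dual form of \cite{FGKV}, the function $s_\mu W_n$ is then supported at $\mu$, with a non-zero norm depending only on $d$ and $n$. The last parts of $\mu$ give the zero divisor of $s$. So $s_\mu W_{n+1}$ lies in the image of $I$, and $J$ maps it to $s_\mu W_n$.
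\end{Proof}

\section{Vanishing of kernels}\label{S3}

Let $\cL$ be a motive on $\Coh^d$. For vector bundles $E,E'$ of the same rank with $\deg E'=\deg E+d$, trivialised along $N$, respectively $2N$, we set
$$\kappa_\cL(E,E'):=\int_\phi\cL(\coker\phi),\qquad
\kappa^\chi_\cL(E,E'):=\int_\phi\cL(\coker\phi)\otimes\cA(\chi(\phi)).$$
Here, and below unless we say otherwise, $\phi$ runs through the homomorphisms $E\to E'$ that are the identity along $N$.

We need a third kernel in rank $r$. Fix $v\in\Sigma$, an integer $a\ge1$ with $2av\le N$, and a differential $\nu_v$ with a pole of order $2a$ at $v$. Let $H_v\subset\GL_r(\cO_N)$ be the group of matrices that are trivial away from $v$, are congruent to $1$ modulo $v^a$, and have last row $(0,\dots,0,1)$. For $1\le j\le r$ put
$$\chi_j(h):=\res_v\Bigl(\nu_v\sum_{i=r-j+1}^{r-1}h_{i,i+1}\Bigr),\qquad
\kappa^j_\cL(E,E'):=\int_{\phi|_N\in H_v}\cL(\coker\phi)\otimes\cA(\chi_j(\phi)).$$

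\begin{Lem}\label{Spread}
For any bounded family of points $E$ of $\cB_n$ there exist a divisor $\Delta$ supported on $\Sigma$ and a number $e$ with the following property. If $\cF$ is equivariant and $\kappa^\chi_{\cL_\cF}(E,E')\ne0$, then $E'(\Delta)$ contains with colength at most $e$ a bundle at which $\pi_!\Xi_n\cF$ is non-zero.
\end{Lem}

\begin{Proof}
Twisting both bundles by $\cO(\Delta)$, trivialised along $2N$ in any way, does not change the kernel. So we may assume that $E$ lifts to a point $(E,s)$ of $\cB'_n$, of bounded degree. Let $\Phi$ be the direct image with compact supports of $\cA(\chi)$ under the orbit map $H_n\to\cB'_n$ of this point. Then $\kappa^\chi_{\cL_\cF}(E,E')$ is the stalk at $E'$ of $K_{\cL_\cF}\pi_!\Phi$. By Proposition \ref{Fock} we have $\Phi\cong\Xi_n\cF'$ for some $\cF'$, and (\ref{Comm}) gives
$$K_{\cL_\cF}\pi_!\Phi\ \cong\ K_{\cL_\cF}K_{\cL_{\cF'}}\pi_!W_n\ \cong\ K_{\cL_{\cF'}}\pi_!\Xi_n\cF.$$
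The assertion now follows from (M1).
\end{Proof}

The next lemma reduces the other two kernels to $\kappa^\chi$.

\begin{Lem}\label{Peel}
Suppose that $\kappa_\cL(E,E')\ne0$ or $\kappa^j_\cL(E,E')\ne0$ in rank $r$. Then there exist an integer $1\le n\le r$, bundles $E_1,E'_1$ of rank $r-n$ trivialised along $N$, and points $E_2,E'_2$ of $\cB_n$, such that
\begin{equation}\label{Levi}
\int_{\phi_1:E_1\to E'_1}\int_{\phi_2:E_2\to E'_2}\Res\cL(\coker\phi_1,\coker\phi_2)\otimes\cA(\chi(\phi_2))\ \ne\ 0.
\end{equation}
In the second case we can achieve $n\ge j$. If $E$ lies in a bounded family, then so does $E_2$, and $E'_2$ contains a quotient bundle of $E'$ with bounded colength. The bounds are independent of $d$, $\cL$ and $E'$.
\end{Lem}

\begin{Proof}
\emph{Step 1: Fourier expansion.} Let $\Psi$ be the given kernel, as a motive in the variable $E$. Consider a sequence $G=(G_0,\dots,G_n)$ of bundles trivialised along $N$, of ranks $r-n,1,\dots,1$. Let $\cN(G)$ be the stack of bundles with an increasing filtration with these graded pieces, and with a splitting along $N$. By Serre duality, homomorphisms $\xi_i:G_i\to G_{i+1}\otimes\Omega_X(N)$ define a function $\langle\xi,\cdot\rangle$ on $\cN(G)$. We construct data with $\xi_1,\dots,\xi_{n-1}\ne0$ and
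\begin{equation}\label{Whit}
\int_{\cN(G)}\Psi\otimes\cA(\langle\xi,\cdot\rangle)\ne0.
\end{equation}

For $n=1$, choose a quotient line bundle $G_1$ of $E$ of bounded degree that is the last coordinate along $N$, and let $G_0$ be the kernel. Then $\Psi$ is non-zero on $\cN(G)$, and Fourier inversion provides $\xi_0$. Given (\ref{Whit}) with $\xi_0\ne0$, put $G'_0:=\ker\xi_0$ and $G'_1:=G_0/G'_0$. Change the trivialisation of $G_0$ so that it is compatible with $G'_0$. This replaces $\Psi$ by its translate under some $g\in\GL_{r-n}(\cO_N)$. The integral (\ref{Whit}) is then the stalk at $G_0$ of a motive on $\cN(G'_0,G'_1)$. Fourier inversion for this motive gives (\ref{Whit}) for the sequence $(G'_0,G'_1,G_1,\dots,G_n)$. We continue until $\xi_0=0$. If $E$ is bounded, so are all the $G_i$ and the orders of the zeros of the $\xi_i$.

In the first case, a translate of $\Psi$ is the same kernel for another trivialisation of $E'$. In the second case suppose that $n<j$. The elements of $H_v$ that differ from $1$ only above the diagonal in column $r-n+1$ act on $\cN(G)$ by changing the splitting. Under them $\Psi$ transforms by $-\chi_j$, and $\langle\xi,\cdot\rangle$ changes by the residue pairing with $\xi_0$. So by (M3) the condition (\ref{Whit}) forces $\xi_0/\nu_v$ to be congruent to $\pm$ the last coordinate modulo $v^a$. Hence $\xi_0\ne0$, and we can choose the $v$-component of $g$ in $H_v$. The translate of $\Psi$ is thus again a kernel $\kappa^j_\cL$, and the process cannot stop before $n\ge j$. At that stage we apply (M1) to the variable $\phi|_N\in H_v$. So in both cases we arrive at (\ref{Whit}) with $\xi_0=0$ and $\Psi=\kappa_\cL(\,\cdot\,,E')$, for some trivialisation of $E'$.

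\emph{Step 2: The constant term.} Put $E_1:=G_0$. The integral is now over filtered subsheaves of $E'$. By (M1) we may fix the saturation $E'_1\subset E'$ of the image of $E_1$. Put $\bar E':=E'/E'_1$. A subsheaf determines a map $\phi_1:E_1\to E'_1$ with cokernel $Q_1$, and a flagged subsheaf $\bar E\subset\bar E'$ with quotient $Q_2$. Since $\xi_0=0$, the function $\langle\xi,\cdot\rangle$ depends only on $\bar E$. For given $\phi_1$ and $\bar E$ the subsheaves form a torsor under $\Hom(\bar E,Q_1)$, and its quotient by $\Hom(\bar E',Q_1)$ is the stack of extensions of $Q_2$ by $Q_1$. With $\cL_2:=\int_{\phi_1}\Res\cL(\coker\phi_1,\cdot\,)$ we therefore get from (M2) that
$$\int_{\cP}\cL_2(\bar E'/\bar E)\otimes\cA(\langle\xi,\bar E\rangle)\ne0.$$
Here $\cP$ classifies the subsheaves $\bar E\subset\bar E'$ with a flag and with isomorphisms of the graded pieces with $G_1,\dots,G_n$, all standard along $N$.

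\emph{Step 3: Shrinking the level.} Extend the trivialisations to bases $e_1,\dots,e_n$ of $\bar E'$ and $g_i$ of $G_i$ over the completed local rings at $\Sigma$. Let $B$ be the group of lower triangular matrices congruent to $1$ modulo $N$. A point of $\cP$ determines a unique $b\in B$ such that $be_i$ lies in the $i$-th step of the flag and maps to $g_i$.

Choose local Laurent series $t_i$ with $t_n=1$ and $\xi_i(t_ig_i)=\pm\nu\,t_{i+1}g_{i+1}$, with a sign to be fixed below. Then $t_{i+1}/t_i$ is integral, because $\xi_i$ has poles at most along $N$. Let $E'_2\supset\bar E'$ and $G^\natural_i\supset G_i$ be the modifications at $\Sigma$ with the bases $t_ie_i$ and $t_ig_i$. The group $B^\natural$ defined like $B$ with respect to the basis $t_ie_i$ is contained in $B$, with finite codimension. By (M1) we may restrict $b$ to one coset of $B^\natural$. After changing the basis $e_i$ by an element of $B$, this coset is $B^\natural$ itself. Modification at $\Sigma$ identifies this part of $\cP$ with the analogous scheme $\cP^\natural$ for $E'_2$ and $G^\natural$. It does not change the quotients $Q_2$.

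Let $\cP'\to\cP^\natural$ classify the splittings along $2N$ of the flagged subsheaf $E_2\subset E'_2$ that are standard along $N$. This is a torsor under the strictly upper triangular part of $H_n$. On $\cP'$ the bundle $E_2$ is trivialised along $2N$. So the inclusion $\phi_2$ has a value $\chi(\phi_2)$, and the maps $\xi_i:G^\natural_i\to G^\natural_{i+1}\otimes\Theta$ define $\langle\xi,E_2\rangle$. Changing the splitting by $h$ changes each of these functions by $\pm\chi(h)$. We fix the sign above so that their sum is invariant. For the splitting given by $b$, the first function is zero and the second is $\langle\xi,\bar E\rangle$. Hence
$$\int_{\cP'}\cL_2(\coker\phi_2)\otimes\cA(\chi(\phi_2))\otimes\cA(\langle\xi,E_2\rangle)\ne0.$$
By (M1) we may fix $E_2$ with its flag and splitting, and this gives (\ref{Levi}). If $E$ is bounded, the orders of the $t_i$ are bounded, which proves the last assertions.
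\end{Proof}

\begin{Prop}\label{Van1}
If $\pi_!\Xi_r\cF=0$, then $\kappa_{\cL_\cF}$ vanishes identically in rank $r$.
\end{Prop}

\begin{Proof}
By Lemma \ref{Spread} the kernel $\kappa^\chi_{\cL_\cF}$ vanishes. So it suffices to show, for arbitrary $\cL$, that $\kappa_\cL\ne0$ implies $\kappa^\chi_\cL\ne0$. We use induction on $r$ and apply Lemma \ref{Peel}. If $n=r$, we are done. Otherwise (\ref{Levi}) says that $\kappa_{\cL_1}\ne0$ in rank $r-n$, where $\cL_1$ is the integral over $\phi_2$. By induction we may change $E_1,E'_1$ so that (\ref{Levi}) holds with the additional factor $\cA(\chi(\phi_1))$.

Put $E:=E_2\oplus E_1(\Delta)$ and $E':=E'_2\oplus E'_1(\Delta)$, with the summands in this order, for a large divisor $\Delta$ supported on $\Sigma$. Then every $\phi:E\to E'$ is lower block triangular, so $\chi(\phi)=\chi(\phi_1)+\chi(\phi_2)$. Its cokernel is the extension of $Q_2$ by $Q_1$ that is determined by the image of the remaining block under
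$$\Hom(E_2,E'_1(\Delta-N))\longrightarrow\Hom(E_2,Q_1).$$
For large $\Delta$ this map is surjective for all $\phi_1$. By (M2) the kernel $\kappa^\chi_\cL(E,E')$ is therefore a twist of our non-zero integral.
\end{Proof}

\begin{Prop}\label{Van2}
Let $1\le m<j\le r$. For any bounded family of bundles $E$ of rank $r$ there is a constant $c$ with the following property. Let $\cG$ be a $\chi$-equivariant motive on $\cB^d_m$ for any $d\ge0$, and put $\cF:=\Lambda I^{n_0-m}\pi^*\cG$ with $n_0>\max(d,r)$. If $\kappa^j_{\cL_\cF}(E,E')\ne0$, then $E'$ has a quotient line bundle of degree at most $c$.
\end{Prop}

\begin{Proof}
Lemma \ref{Peel} gives (\ref{Levi}) with $n>m$. By (\ref{Comm}) and (M1) there is a geometric point $y\in Y^{d_1}$ with $\kappa^\chi_{\cL_{\cF_y}}(E_2,E'_2)\ne0$, where $\cF_y$ is the restriction of $\cF$ to $Y^{d_2}\times\{y\}$. Since $L_y$ commutes with $I$ and with $\pi^*$, we have $\cF_y\cong\Lambda I^{n_0-m}\pi^*L_y\cG$ as $\fS_{d_2}$-equivariant motives. So $\Xi_n\cF_y\cong I^{n-m}\pi^*L_y\cG$ by Proposition \ref{Fock}.

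The motive $\pi^*L_y\cG$ is constant on the fibre of $\pi$ over a bundle $G$. Its Fourier transform is thus supported on extensions of $G$ whose class annihilates $\Hom(\Theta^{m-1},G(-N))$. Such an extension is isomorphic to $\Theta^m\oplus G$. Each further application of $I$ leads to extensions of the previous bundles. So every bundle at which $\pi_!\Xi_n\cF_y$ is non-zero has $\Theta^m$ as a quotient. By Lemma \ref{Spread} the bundle $E'_2$ has a quotient line bundle of degree bounded above, and by Lemma \ref{Peel} so has $E'$.
\end{Proof}

\section{Hecke correspondences}\label{S4}

We first recall the moduli spaces. Let $D$ be a central simple algebra of dimension $r^2$ over $F$ that is split at $\infty$, and let $\cD$ be a sheaf of maximal orders. Let $\fn$ be a non-zero proper ideal of $A$. From now on $\Sigma$ consists of $\infty$, the primes dividing $\fn$, and the places where $D$ ramifies. Lengths of $\cD$-modules are measured after Morita equivalence.

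Let $\mathfrak B$ be the smooth stack over $\Fq$ of increasing chains $\cE=(\cE_i)_{i\in\mathbb Z}$ of locally free right $\cD$-modules of rank one, trivialised along $\fn$, such that $\cE_{i+r\deg\infty}=\cE_i(\infty)$ and the successive quotients have length one and lie at successive Frobenius conjugates of a point above $\infty$. Write $\cE[d]$ for the chain $(\cE_{i+d})$, and $\tau\cE$ for the Frobenius pullback of $\cE[-1]$. For a point $\theta$ of $Y$ consider the correspondence on $\mathfrak B$ that classifies inclusions
\begin{equation}\label{Corr}
t:\tau\cE\hookrightarrow\cE^+\quad\text{with cokernel of length one at }\theta,
\end{equation}
with the projections $c_1=\cE^+$ and $c_2=\cE$. The map $c_2$ is a $\P^{r-1}$-bundle. The fixed points are the \emph{$\cD$-elliptic sheaves} of level $\fn$. Those with $\deg\cE_0=\deg\cD$ form a smooth quasi-projective scheme of relative dimension $r-1$ over $Y$, which is projective if $D$ is a division algebra \cite[\S\S4--6]{LRS}. Let $M=M_\fn$ be its generic fibre. If $\cD$ is the matrix algebra over $\cO_X$, then $M=M^r_{A,K(\fn)}$ by Drinfeld's dictionary \cite{BS}. We call this the \emph{split case}.

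For $f\in\bH_r$ of degree $d$ and $h\in(\cD/\fn)^\times$, consider the scheme of homomorphisms $\phi:\cE\to\cE'[d]$ of $\cD$-elliptic sheaves that are isomorphisms near $\Sigma$ and equal to $h$ along $\fn$. It is finite \'etale over both factors of $M\times M$. Weighting its components by $f(\coker\phi)$ gives a class
$$[f,h]\in\CH^{r-1}(M\times M),\qquad [f]:=[f,1].$$
The definition of $[f]$ extends to $\T$ as usual. Since finite \'etale correspondences act on Chow groups, the $T$ with $[T]=0$ form an ideal. Let $\bR=\bR_\fn$ be the quotient of $\T$ by this ideal. Transposition is an involution of $\bR$, which takes a character to a twist of its dual. The element $q_x^{-r(r-1)/2}e_{x,r}$ acts by twisting with $\cO(x)$, so it has finite order in $\bR$.

If $\fn'\subset\fn$ has no prime factors outside $\Sigma$, pushforward maps $[T]_{\fn'}$ to a positive multiple of $[T]_\fn$. Thus $\bR_\fn$ is a quotient of $\bR_{\fn'}$. Until the proof of Theorem \ref{Main} we therefore assume that $\fn$ is divisible by a high power of each prime in $\Sigma\smallsetminus\{\infty\}$. Then $M$ maps to an open substack $U\subset\mathfrak B$ that is a quasi-projective scheme \cite[\S4]{LRS}.

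We use the following facts about traces. Let $(c_1,c_2):C\to Z\times Z$ be a correspondence of separated schemes of finite type over a field, and let $\cK$ be a constructible motive on $Z$. A map $u:c_1^*\cK\to c_2^!\cK\langle-e\rangle$ has a trace $\Tr(u)\in\CH_e(\Fix(C))$. It is compatible with open restriction, and it has the following properties \cite[\S\S6--7]{FK}, \cite[\S\S3--5]{Jin}.
\begin{itemize}
\item[(T1)] The trace commutes with direct image along proper maps of correspondences.
\item[(T2)] Call a closed subscheme of $Z$ \emph{contracted} if its ideal $\mathcal I$ satisfies $c_1^{-1}\mathcal I\cdot\cO_C\subset(c_2^{-1}\mathcal I\cdot\cO_C)^2$. The part of $\Fix(C)$ above it is open and closed, and there $\Tr(u)$ is the trace of the restriction of $u$ to that subscheme.
\item[(T3)] Suppose that $Z$ is smooth, that $c_2$ is smooth of relative dimension $e$, and that $\Fix(C)$ is smooth of dimension $e$. If $\cK$ is dualisable, then $\Tr(u)$ is $[\Fix(C)]$ times the trace of $u:c_1^*\cK\to c_2^*\cK$ on stalks. (This is the formula for the fundamental class as a trace, tensored with $\cK$.)
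\end{itemize}

\begin{Prop}\label{Trace}
Let $N$ be sufficiently large in terms of $\fn$. There exist a bounded family $\mathfrak U$ of bundles of rank $r$ and numbers $b_d\to\infty$ with the following property. Let $\cF$ be a constructible equivariant motive on $Y^d$ over $\Fq$, and let $f$ be the trace function of $\cL:=\cL_\cF$.
\begin{itemize}
\item[(a)] If $\kappa_\cL$ vanishes in rank $r$, then $[f]=0$.
\item[(b)] Let $D$ be split at $v$, and let $v^{2a}$ divide $\fn$. Suppose that $\kappa^j_\cL(E,E')=0$ whenever $E\in\mathfrak U$ and all quotient line bundles of $E'$ have degree at least $b_d$. Then $\sum_h\psi(\chi_j(h))\,[f,h]=0$, where $h$ runs through the image of $H_v(\Fq)$ in $(\cD/\fn)^\times$.
\end{itemize}
\end{Prop}

\begin{Proof}
Extension of the base field is injective on our Chow groups. So we work over $k=\bar F$, with $\theta$ the generic point.

\emph{Step 1: The motive.} Let $V\to U\times U[d]$ be the linear scheme of homomorphisms of chains $\phi:\cE\to\cE'$. Let $\bar V$ be its projective completion, with coordinates $[\phi:z]$, and let $Z\subset V$ be the open locus where $\phi$ is an isomorphism near $\Sigma$. Let $G$ be the algebraic group $(\cD/\fn)^\times$, and $\Coh^d_\cD$ the stack of torsion $\cD$-modules of length $d$ on $Y$. Then $(\coker\phi,\phi|_\fn)$ defines a smooth map $Z\to\Coh^d_\cD\times G$.

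The construction of $\cL_\cF$ applies verbatim on $\Coh^d_\cD$ and is compatible with Morita equivalences. These exist on $Y_k$ by Tsen's theorem. Over $\Fq$ they exist on a Nisnevich neighbourhood of any finite set of closed points, so the trace function is again $f$. On $G$ take the skyscraper at $1$ in case (a), and $\cA(\chi_j)$ on the image of $H_v$ in case (b). Let $\cK$ be the pullback to $Z$ of the exterior product, extended by zero to $\bar V$.

We claim that the direct image of $\cK$ on $U\times U[d]$ is zero. Choose a bundle $P$ of rank $r$ on $X_k$ with $\cD_k\subset\mathcal End(P)$, and put $E:=\cE_0\otimes_\cD P$. For $\cE\in U$ these bundles form a bounded family $\mathfrak U$. For $\cE'\in U[d]$, periodicity shows that the quotient line bundles of $E'$ have degree at least some $b_d\to\infty$. The maps $\phi$ in the fibre of $Z$ correspond to certain maps $E\to E'$ that are isomorphisms at $\Sigma$. Both the condition of preserving the chains and the value $\phi|_\fn$ depend only on the restriction to $N$, provided that $\mathcal End(P)(-N)\subset\fn\cD_k$. Fix this restriction, in case (b) only away from $v$. The integral over the resulting fibre is $\kappa_\cL(E,E')$, respectively $\kappa^j_\cL(E,E')$, for suitable trivialisations. So the claim follows from (M1).

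\emph{Step 2: The correspondence.} Two copies $t,t'$ of (\ref{Corr}) define a correspondence on $U\times U[d]$ with fixed locus $M\times M$. Above it define a correspondence $\bar C$ on $\bar V$, with $c_1=[\phi^+:z^+]$ and $c_2=[\phi:z]$, by the closed condition
$$[\phi^+\circ t:z^+]=[t'\circ\tau\phi:z^q].$$
This makes sense because composition with $t$ and composition with $t'$ are injective on fibres. The locus $z=0$ is contracted. On $V$, the locus $V\smallsetminus Z$ is defined by the product of the determinants of $\phi$ along $\Sigma$, taken over a period of the chain. It is contracted, because $t$ and $t'$ are isomorphisms near $\Sigma$. Both loci have the same preimages under $c_1$ and $c_2$. Let $C$ be the restriction of $\bar C$ to $Z$. Taking determinants shows that on $C$ the divisor of $\phi^+$ is the Frobenius image of the divisor of $\phi$.

Let $C^\circ\subset C$ be the open locus where the divisor of $\phi^+$ avoids $\theta$. At a fixed point this divisor is $\Fq$-rational, so $C^\circ$ contains $\Fix(C)$. On $C^\circ$ the modification $t'$ is determined by $t$, and $\coker\phi^+$ is the Frobenius pullback of $\coker\phi$. Thus $c_2$ is smooth of relative dimension $r-1$ on $C^\circ$, and $C^\circ$ covers the Frobenius of $\Coh^d_\cD\times G$. The Frobenius structure of our motives gives
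$$u^\circ:\ c_1^*\cK\longrightarrow c_2^*\cK=c_2^!\cK\langle1-r\rangle\qquad\text{on }C^\circ.$$

We extend $u^\circ$ to $\bar C$. Let $Z^\flat\to Z$ be the finite map that orders the divisor of $\phi$. The correspondence $C$ lifts to a correspondence $C^\flat$ on $Z^\flat$ that covers the Frobenius of $Y^d$. Let $\tilde Z\to Z^\flat$ classify the complete flags of $\coker\phi$. This map is proper, and $\tilde Z$ is smooth. Hence the maps $c_1^*\cS_d\to c_2^!\cS_d\langle1-r\rangle$ on $C^\flat$ are the cycle classes of dimension $\dim\tilde Z+r-1$ on $\tilde Z\times_{Z^\flat}C^\flat\times_{Z^\flat}\tilde Z$. Over $C^\circ$ the Frobenius structure is the graph of the Frobenius pullback of flags, and we take the closure of this cycle. Now tensor with the Frobenius structures of $\cF$ and of the motive on $G$, push forward to $Z$, and compose with the inclusion of the $\fS_d$-invariants and the projection to them. Extension by zero gives the desired map $u$ on $\bar C$.

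\emph{Step 3: The trace.} By (T1) and Step 1, the image of $\Tr(u)$ in $\CH_{r-1}(M\times M)$ is zero. By (T2) the fixed points outside $Z$ do not contribute, so we may compute on $C^\circ$. Each fixed point lies above an $\Fq$-point $(Q,h)$ of $\Coh^d_\cD\times G$. The preimage of the closure of this point is contracted. So by (T2) we may restrict to it, and then to its open part $Z_{Q,h}$, the preimage of the point itself. This scheme is smooth. On it $\cK$ is pulled back from the classifying stack of $\mathrm{Aut}(Q)$, and is therefore dualisable. The fixed locus is the scheme of homomorphisms of $\cD$-elliptic sheaves of type $(Q,h)$, which is \'etale over $M$. By (T3) its multiplicity is the trace of Frobenius at $(Q,h)$. Hence the image of $\Tr(u)$ is the class in (a), respectively (b).
\end{Proof}

\section{Algebraic versus automorphic eigenvalues}\label{S5}

The set $\cB_r(\Fq)$ is the ad\`elic double quotient for $\GL_r$ of principal level $2N$.

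\begin{Thm}\label{Auto}
Let $N$ be as in Proposition \ref{Trace}. If $T\in\T$ annihilates the finitely supported functions on $\cB_r(\Fq)$, then $[T]=0$.
\end{Thm}

\begin{Proof}
The annihilator is a graded ideal. So after multiplying by a unit we may assume that $T$ lies in $\bH_r$ and has degree $d$. The function $TW_r\in\bW^d_r$ has finite support and satisfies $\pi_!(TW_r)=T\pi_!W_r=0$. On the fibre $\pi^{-1}(E)$ over a point $E\in\cB_r(\Fq)$ it is therefore a linear combination of functions $\psi\circ g$ with $g$ affine and non-constant. So $TW_r$ is a linear combination of the trace functions of the motives $\Phi_{E,g}\in\cW^d_r$ obtained by integrating $\cA(\chi)\boxtimes\cA(g)$ along the action map $H_r\times\pi^{-1}(E)\to\cB'_r$.

By (M3) we have $\pi_!\Phi_{E,g}=0$. By Proposition \ref{Fock} we have $\Phi_{E,g}\cong\Xi_r\cF$ for a constructible $\cF$ over $\Fq$. By Propositions \ref{Van1} and \ref{Trace} (a), the trace function $f$ of $\cL_\cF$ satisfies $[f]=0$. Finally, $f\mapsto fW_r$ is injective on $\bH_r$ by Lemma \ref{Shin}. So $T$ is a linear combination of these $f$.
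\end{Proof}

Up to twist there are finitely many cuspidal systems of rank at most $r$ and level $2N$. Their sums $\bigoplus_i\lambda_iz_i^{\deg}$ of total rank $r$ form finitely many \emph{families}, each given by a homomorphism $\T\to\C[z_1^{\pm1},z_2^{\pm1},\dots]$. These homomorphisms are finite, because the entries of $z_i^{\deg x}\lambda_{i,x}$ are roots of the Hecke polynomial at $x$. By the spectral decomposition \cite{MW}, an element that vanishes on all families annihilates the finitely supported functions. So Theorem \ref{Auto} makes $\bR$ a quotient of the coordinate ring of the union of the families. In particular \emph{$\bR$ is finitely generated, and each of its characters is a sum of cuspidal systems.}

\begin{Thm}\label{Disc}
For every character $\lambda$ of $\bR$ there exist a factorisation $r=ml$ and a cuspidal system $\lambda_1$ of rank $m$ such that $\lambda_x=\bigoplus_{i=0}^{l-1}q_x^{-i}\lambda_{1,x}$ for all $x\in Y$. The weight of $\lambda_1$ is $r+l-2$. The algebra $\bR$ is finite dimensional.
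\end{Thm}

\begin{Proof}
Write $\lambda=\bigoplus\lambda_i$ with cuspidal $\lambda_i$. Let $\lambda_1$ have the largest weight, and let $m$ be its rank. Fix a closed point $v\in Y$. The irreducible spherical representation of $\GL_r(F_v)$ with parameter $\lambda_v$ is parabolically induced from an unramified character of a Levi subgroup \cite[Thm.\,4.2]{Zel}. Let $j$ be the number of blocks. Correspondingly $\lambda_v$ is the union of $j$ segments $\{\alpha,q_v^{-1}\alpha,q_v^{-2}\alpha,\dots\}$. We claim that $j\le m$. Suppose that $j>m$.

\emph{A vector.} The direct limit over $b$ of the groups $\CH^{r-1}(M_{\fn v^b}\times M_\fn)$ carries commuting actions of $\GL_r(F_v)$ and of the Hecke algebra away from $v$. The submodule generated by the diagonal has $\bR$ as its space of $\GL_r(\cO_v)$-invariants. So it has an irreducible spherical quotient $\Pi$ with the eigenvalues $\lambda$. By the Leibniz rule, the $j$-th derivative $\Pi^{(j)}$ is its highest non-zero derivative. Thus the restriction of $\Pi$ to the mirabolic subgroup contains the representation compactly induced from $\Pi^{(j)}\otimes(\psi\circ\chi_j)$ on $\GL_{r-j}\ltimes U_j$, where $U_j$ is the unipotent group of the last $j$ columns \cite[\S\S3--4]{BZ}. The isomorphism class of this representation does not depend on $\nu_v$.

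Choose $a$ so that $\Pi^{(j)}$ has a non-zero vector of level $v^a$. Let $\tilde H_v$ be the congruence subgroup of level $v^a$ in the mirabolic subgroup. On the intersection of $\tilde H_v$ with $\GL_{r-j}\ltimes U_j$, our vector transforms by $\psi\circ\chi_j$. It therefore extends to an induced function supported on $(\GL_{r-j}\ltimes U_j)\tilde H_v$ that is an eigenvector of $\tilde H_v$ for $\psi\circ\chi_j$. The same holds for the inverse character. Every vector of $\Pi$ lifts to a combination of finite \'etale correspondences, and composition with these preserves rational equivalence. So for large $b$ and all $f$ prime to $v$ we have
\begin{equation}\label{Kill}
\sum\nolimits_h\psi(\chi_j(h))\,[f,h]=0\ \text{ at level }\fn v^b\quad\Longrightarrow\quad\lambda(f)=0.
\end{equation}

\emph{A relation.} We apply the preceding sections with $\Sigma\cup\{v\}$ in place of $\Sigma$, and with a large $N$. Cuspidal representations are generic, so they contain $\psi\circ\chi$-equivariant vectors for all large $N$ \cite{Rodier}. Thus there is a non-zero $\psi\circ\chi$-equivariant cusp form $\sigma$ on $\cB_m(\Fq)$ on which the adjoint of each $s_\mu$ acts by $s_\mu(\lambda_1^\vee)$. By Lemma \ref{Shin}, in degree $d$ we have
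$$\pi^*\sigma=\gamma_d\,\langle\pi^*\sigma,W_m\rangle\,f_dW_m,\qquad
f_d:=\sum_{\deg\mu=d}s_\mu(\lambda_1^\vee)\,s_\mu,$$
with $\gamma_d\ne0$. The inner product is non-zero. Otherwise $\pi^*\sigma$ would vanish, although every bundle lies in the image of $\pi$ after twisting by a multiple of a point of $Y\smallsetminus\{v\}$.

By Lemma \ref{Shin} again, $f_dW_r$ is a multiple of $I^{r-m}\pi^*\sigma$. In degree $d$ the function $\sigma$ has finite support. So it is a linear combination of the trace functions of motives $\cG$ obtained by integrating $\cA(\chi)$ along orbit maps. By Proposition \ref{Fock}, the element $f_d\in\bH_r$ is then a linear combination of trace functions of motives $\cL_\cF$ with $\cF$ as in Proposition \ref{Van2}. For large $d$ we have $b_d>c$. Hence Propositions \ref{Van2} and \ref{Trace} (b), together with (\ref{Kill}), give $\lambda(f_d)=0$.

By Cauchy's identity this means that
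$$\sum_d\lambda(f_d)z^d=\prod_iL(Y\smallsetminus\{v\},\lambda_i\otimes\lambda_1^\vee,z)$$
is a polynomial. But the factor with $i=1$ has a pole at $z=q^{-1}$. Each $\lambda_i\otimes\lambda_1^\vee$ has weight at most $0$, so by \cite{Deligne} no factor vanishes there. This contradiction proves the claim.

\emph{Conclusion.} Each segment contains at most one entry of maximal absolute value, and $\lambda_{1,v}$ supplies $m$ such entries. So $j=m$, and the segments begin with the entries of $\lambda_{1,v}$. Applying this to the transposed character shows that each segment ends in an entry of minimal absolute value. Thus all segments have the same length $l=r/m$, which proves the formula. Since $q_x^{-r(r-1)/2}e_{x,r}$ has finite order in $\bR$, the average weight is $r-1$, and only finitely many twists of any given $\lambda_1$ can occur. So the finitely generated algebra $\bR$ has finitely many characters.
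\end{Proof}

\section{Finiteness results}\label{S6}

Call a class on $M\times M$ \emph{decomposable} if over $\bar F$ it is a sum of exterior products $\alpha\times\beta$. In the split case we require in addition that each $\beta$ has codimension zero. The decomposable classes form an ideal $\fd\subset\bR$, and they are preserved by pushforward to a lower level. The following is a geometric form of the method of Godement and Jacquet.

\begin{Lem}\label{GJ}
Let $\eta$ be a character of the ray class group $\Pic_\fn(\Fq)$ with $\eta(\infty)=1$. For all large $d$ the class $\sum_{\deg\fa\le d}\eta(\fa)[h_\fa]$ is decomposable.
\end{Lem}

\begin{Proof}
We work over $\bar F$. Let $Z_d$ be the scheme of all homomorphisms $\phi:\cE\to\cE'[d]$ of $\cD$-elliptic sheaves that are the identity along $\fn$. The maps induced by $\phi$ on the successive quotients of the chains are Frobenius pullbacks of each other. By periodicity they satisfy an \'etale equation. So on an open and closed subscheme they all vanish, and elsewhere they are all isomorphisms. The former subscheme is $Z_{d-1}$. Thus $Z_d$ is smooth of dimension $r-1$, and its class is $\sum_{\deg\fa\le d}[h_\fa]$.

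The reduced norm of $\cE_0$ in $\Pic_\fn$ satisfies a Lang equation, so it is locally constant on $M$. Hence the class of the divisor of $\phi$ modulo $\infty$ depends only on the connected component of $M\times M$. It therefore suffices to treat $\eta=1$.

Let $\cH$ be the bundle of local homomorphisms of chains $\cE\to\cE'[d]$. The maps $\phi\mapsto\phi\circ t$ and $\tau\phi\mapsto t'\circ\tau\phi$ embed $\cH$ and its Frobenius pullback into the bundle of homomorphisms $\tau\cE\to\cE'[d]$. Let $\cH'$ be the sum of the images. Its quotient by the second image is supported at $\theta$, where after Morita equivalence it is the bundle
$$\cN=\Hom\bigl((\tau\cE)_\theta/\ker t,\ \coker t'\bigr)$$
of rank $r-1$ on $M\times M$. This is an exterior tensor product with the line bundle $\coker t'$. So $c_{r-1}(\cN)$ is a sum of exterior products. In the split case $\coker t'$ is the dual Lie algebra of the universal Drinfeld module, which is the sheaf of modular forms of weight one in \cite{BBP}. The leading coefficient of the action of a non-constant element of $A$ trivialises a positive power of it. So $c_{r-1}(\cN)$ is decomposable in both cases.

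For large $d$, the sections of $\fn\cH$ and $\fn\cH'$ over $X$ form vector bundles $V$ and $V'$ on $M\times M$, with an exact sequence $0\to\Fr^*V\to V'\to\cN\to0$. Here $\Fr$ is the absolute $q$-Frobenius. Let $\rho$ be the locally constant rank of $V$. Let $\tilde V$ be the bundle of sections $\phi$ of $\cH$ that equal a scalar $z$ along $\fn$. It is an extension of $\cO$ by $V$. The expression $z^{q-1}\phi\circ t-t'\circ\tau\phi$ is a section of $V'(q)$ on the bundle of lines $\P(\tilde V)$. It has no zero with $z=0$, so its zero scheme is $Z_d$, which has the expected dimension. The class of $Z_d$ is therefore
$$q^\rho\,c_\rho(V(1))\,c_{r-1}(\cN(1)).$$
Now $c_1(\cO(1))\,c_\rho(V(1))=c_{\rho+1}(\tilde V(1))=0$, and $c_\rho(V(1))$ has degree one on the fibres. So the pushforward to $M\times M$ is $q^\rho c_{r-1}(\cN)$.
\end{Proof}

\begin{Prop}\label{Cusp}
Every character of $\bR/\fd$ is cuspidal.
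\end{Prop}

\begin{Proof}
Such a character $\lambda$ remains one at every deeper level with the same $\Sigma$. So by Lemma \ref{GJ}, for every id\`ele class character $\eta$ that is unramified on $Y$ and trivial at $\infty$, the series
\begin{equation}\label{Poly}
L(Y,\lambda\eta,z)=\sum\nolimits_\fa\eta(\fa)\lambda(h_\fa)z^{\deg\fa}
\end{equation}
is a polynomial that vanishes at $z=1$. Suppose that $l>1$ in Theorem \ref{Disc}. The cuspidal summands of $\lambda$ then have weights $\omega\ge r-l=(m-1)l$.

Let $m>1$. The $L$-function on $Y$ of each summand is a polynomial. Its inverse roots have weight $\omega+1$, or they are Frobenius eigenvalues on inertia invariants at $\Sigma$. The latter have weight at least $\omega-(m-1)\ge(m-1)(l-1)>0$ by \cite[1.8.4]{Deligne}. So (\ref{Poly}) for $\eta=1$ does not vanish at $1$.

Let $m=1$. Then $\lambda_x=\eta_0(x)\{1,q_x,\dots,q_x^{r-1}\}$ for a character $\eta_0$ of finite order. Choose $\eta$ so that $\eta_0\eta$ ramifies at all places in $\Sigma\smallsetminus\{\infty\}$. The zero at $z=1$ can then only come from the missing Euler factor at $\infty$. Hence $\eta_0$ is trivial at $\infty$, and we may take $\eta=\eta_0^{-1}$. But then (\ref{Poly}) is $\prod_{i=0}^{r-1}Z(Y,q^iz)$, which has a pole at $z=q^{-r}$.
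\end{Proof}

\begin{Thm}\label{Main}
Let $r\ge2$. Let $M$ be the variety $M_\fn$ for any $D$ and $\fn$ as in Section \ref{S4}, or the variety $M^r_{A,K}$ for any fine $K\supset K(\fn)$. Let $\bR$ be the image of $\T$ in $\CH^{r-1}(M\times M)$.
\begin{itemize}
\item[(a)] The algebra $\bR$ is finite dimensional, and it is a product $\bR_{\rm cusp}\times\bR_0$.
\item[(b)] The factor $\bR_{\rm cusp}$ is semisimple. Its characters are cuspidal of weight $r-1$.
\item[(c)] The factor $\bR_0$ consists of decomposable classes.
\item[(d)] For $M=M^r_{A,K}$ we have $\bR_0=0$. Thus there is a level supported on $\Sigma$ such that $[T]=0$ for every $T$ that annihilates the cusp forms on $\GL_r$ of that level.
\end{itemize}
\end{Thm}

\begin{Proof}
All assertions descend under pushforward, so we may keep our assumption on $\fn$. By Theorem \ref{Disc} the algebra $\bR$ is a finite product of local algebras. Let $\bR_{\rm cusp}$ be the product of those at the cuspidal characters, which have weight $r-1$. By Proposition \ref{Cusp} the complementary factor $\bR_0$ lies in $\fd$.

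By the theorem of Jacquet and Shalika \cite{JS}, the only family through a cuspidal system is that of its twists. Its coordinate ring is a graded subring of $\C[z^{\pm1}]$ that contains a unit of non-zero degree, so it has the form $\C[z^{\pm e}]$. The finite order of $q_x^{-r(r-1)/2}e_{x,r}$ imposes a separable equation on $z$. Hence $\bR_{\rm cusp}$ is reduced.

In the split case the identity element of $\bR_0$ has the form $\sum_i\alpha_i\times[M_i]$, where the $M_i$ are the connected components of $M_{\bar F}$. It is invariant under transposition, so it also equals $\sum_i[M_i]\times\alpha_i$. Restrict it to $M\times\{x\}$ for a point $x\in M_i$. The first expression gives $\alpha_i$. The second gives $0$, because $r>1$. So $\bR_0=0$.
\end{Proof}

\section{Reduction to finite fields}\label{S7}

Now let $D$ be a division algebra. Fix a closed point $o\in Y$, and let $M_o$ be the fibre over $o$, which is smooth and projective over $k(o)$. Specialisation of cycles is compatible with the composition of correspondences. So $\bR$ acts on the Chow motive of $M_o$, and it commutes with the Frobenius endomorphism $\Fr_o$. The following congruence relation is classical for Drinfeld modules. We include the argument for completeness.

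\begin{Lem}\label{ES}
On $M_o\times M_o$ we have $\sum_{i=0}^r(-1)^i\,\Fr_o^{\,r-i}\circ{}^t[e_{o,i}]=0$.
\end{Lem}

\begin{Proof}
The $\cD$-elliptic sheaves between $\cE(-o)$ and $\cE$ form a proper scheme over the moduli space. They correspond to the finite strict submodules of the $o$-torsion in the divisible $\cO_o$-module of $\cE$, which has dimension one and height $r$ \cite{LRS,HS}. At a geometric point $x$ of $M_o$, such a submodule is determined by the order of its connected part and by its \'etale part. So the closure of ${}^t[e_{o,i}]$ is a finite correspondence. Its value at $x$ is the reduction of its value at a lift $\tilde x$ to generic characteristic, and it suffices to check the identity on these values.

The $o$-torsion at $\tilde x$ is $k(o)^r$. The points that reduce to zero form a subspace of some dimension $n\ge1$. Consider the subspaces that meet it in dimension $i_1$ and have a given image of dimension $i_2$ in the quotient. Their number is $\binom n{i_1}_{q_o}q_o^{(n-i_1)i_2}$. They all reduce to $\Fr_o^{i_1}$ composed with the same \'etale isogeny. Let $u_i(x)$ be the sum of the quotients of $x$ by the \'etale submodules of rank $i$. By the $q$-binomial theorem,
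$$\sum_i{}^t[e_{o,i}](x)\,z^i=\prod_{i=0}^{n-1}(1+q_o^i\,\Fr_o\,z)\cdot\sum_iq_o^{ni+i(i-1)/2}u_i(x)\,z^i.$$
The factor $1+\Fr_o\,z$ gives the assertion.
\end{Proof}

\begin{Thm}\label{Parshin}
Let $D$ be a central division algebra of dimension $r^2>1$ over $F$ that is split at $\infty$. Let $\fn$ be a non-zero proper ideal of $A$, and let $o$ be a prime of $A$ that does not divide $\fn$ and at which $D$ is split. Let $V$ be the base change of $M_o$ to any finite extension $k$ of $k(o)$. Then for every integer $j\ne(r-1)/2$:
\begin{itemize}
\item[(a)] The motivic cohomology group $H^i(V,\Q(j))$ is zero for $i\ne2j$.
\item[(b)] The space $\CH^j(V)_\Q$ is finite dimensional, and every numerically trivial class in it is zero.
\item[(c)] The cycle map identifies $\CH^j(V)\otimes\Q_\ell$ with the generalised eigenspace of Frobenius for the eigenvalue $1$ in $H^{2j}(V_{\bar k},\Q_\ell(j))$.
\end{itemize}
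In particular, if $r$ is even, then $K_i(V)\otimes\Q=0$ for all $i>0$, rational and numerical equivalence agree on $V$ with rational coefficients, and $V$ satisfies the Tate conjecture.
\end{Thm}

\begin{Proof}
We may extend the coefficients to $\C$. By Theorem \ref{Main} the diagonal is a sum of orthogonal idempotents $\varepsilon_0+\sum_\lambda\varepsilon_\lambda$, where $\varepsilon_0$ is decomposable and $\T$ acts on $\varepsilon_\lambda$ by a cuspidal system of weight $r-1$. The transposed system has the same weight. By Lemma \ref{ES}, the Frobenius of $V$ therefore satisfies on $\varepsilon_\lambda$ a polynomial equation whose roots have absolute value $|k|^{(r-1)/2}$. It acts on $H^i(V,\Q(j))$ as multiplication by $|k|^j$; see \cite{Soule,Geisser}. By \cite{Deligne} its eigenvalues on $H^{2j}(V_{\bar k},\Q_\ell)$ have absolute value $|k|^j$. Since $j\ne(r-1)/2$, each $\varepsilon_\lambda$ annihilates these groups, and $\varepsilon_0$ acts on them as the identity.

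By a transfer argument we may enlarge $k$. Then $\varepsilon_0=\sum_n\alpha_n\times\beta_n$ with homogeneous classes on $V$. So $\varepsilon_0$ factors through a sum of Tate motives, and (a) follows from Quillen's theorem that the higher $K$-groups of a finite field are torsion. On $\CH^j(V)$ and on $H^{2j}(V_{\bar k})$ we obtain the identity
$$\gamma=\sum_n\deg(\gamma\cdot\alpha_n)\,\beta_n,$$
where the sum is over those $n$ for which $\beta_n$ has codimension $j$. This proves (b). It also shows that the cycle map is injective and that its image is all of $H^{2j}$, which proves (c).

If $r$ is even, no integer $j$ is excluded, and $K_i(V)\otimes\Q=\bigoplus_jH^{2j-i}(V,\Q(j))$.
\end{Proof}

\end{document}
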